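\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}

\title{Selecting Points in Euclidean Space Through Coarsenings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choose a fraction $\alpha$ of the $d$-simplices spanned by $n$ points in
$\R^d$. The second selection lemma provides a point in
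$\Omega(\alpha^{s_d}n^{d+1})$ of them. The exponent $s_d$ governs the known
bounds on halving hyperplanes in high dimension, and the best values so far
were of order at least $d^4$.

We prove the lemma with $s_d=d+1$. The simplices may be drawn by any
continuous map, and in this generality the exponent is optimal. The proof
coarsens the vertex set linearly, and sandwiches the given complex between
two copies of a triangulated simplex.

As consequences we obtain the bound $O(n^{d-1/d})$ for halving hyperplanes in
$\R^d$, which is an improvement for every $d\geq4$, and a conjecture of Dey
and Pach on crossing simplices spanned by generic points. A simpler
coarsening proves the fractional Helly conjecture of Kalai and Meshulam for
open sets in $\R^d$.
\end{abstract}

\section{Introduction}
Take $n$ points in $\R^d$ and $\alpha\binom{n}{d+1}$ of the $d$-simplices
they span. By the second selection lemma~\cite{BFL,ABFK}, some point lies in
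at least $c_d\,\alpha^{s_d}\binom{n}{d+1}$ of the chosen simplices. How small
$s_d$ can be has been asked since the lemma first appeared, mainly because
$n$ points in $\R^{d+1}$ have $O(n^{d+1-1/s_d})$ halving hyperplanes.

For $\alpha=1$ the lemma is due to B\'ar\'any~\cite{Barany}, and
Gromov~\cite{Gromov} showed that the simplices then need not be straight.
His argument exploits that a complete complex stays highly connected when a
few faces are removed. An arbitrary complex need not even be connected.

Botnan and Spreemann~\cite{BS} meet a related obstacle when approximating
persistent homology. They shrink a nerve by merging its vertices into
clusters. The coarsened cover is not good, and no map of covers leads back to
the original one. By enlarging its sets to good ones they nevertheless obtain
\emph{linear} maps in both directions. Our argument for point
selection has a similar outline. We coarsen the vertex set, enlarge each fibre of the given map to
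a good family, and obtain a linear map from $\R^d$ back to the complex on the
level of chains.

\subsection{Contributions}
Let $K$ be a simplicial complex with $f_i$ faces of dimension $i$. Our main
result, Theorem~\ref{thm:select}, says that every continuous map
$|K|\to\R^d$ covers some point by at least
\[
  c_d\,(f_d/f_{d-1})^{d+1}
\]
faces of dimension $d$. No expansion or connectivity is assumed. This gives
$s_d=d+1$, and Example~\ref{ex:sharp} shows that no smaller exponent works
for continuous maps. The topological selection problem is thereby settled up
to a constant factor.

Two geometric statements follow. First, $n$ points in $\R^d$ have
$O(n^{d-1/d})$ halving hyperplanes. Second, if a family of $d$-simplices on
$n$ generic points has no $k$ vertex-disjoint members with a common interior
point, then it has $O(kn^d)$ members. The order $n^d$ was conjectured by Dey
and Pach~\cite{DP}; see also~\cite{Suk}. We do not determine the best
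exponent for \emph{straight} simplices, nor the true number of halving
hyperplanes.

Independently of these results, a finite-dimensional coarsening yields a
fractional Helly theorem for non-good covers, which was conjectured by Kalai
and Meshulam.

\subsection{Outline}
Section~\ref{sec:back} fixes notation. In Section~\ref{sec:coarse} we
construct the coarsening, show that sparse families are good for it, and
derive a sandwich theorem. Section~\ref{sec:select} contains the selection
theorem, its sharpness and its geometric consequences. Non-good covers are
treated in Section~\ref{sec:helly}.

\subsection{Related work}
B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL} proved the second selection
lemma in the plane. Alon \textit{et al.}~\cite{ABFK} obtained
$s_d=(4d+1)^{d+1}$ from the coloured Tverberg theorem~\cite{ZV}. The best
general exponents known to us come from the method of Rubin~\cite{Rubin}, and
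are polynomials in $d$ of degree at least four. In the plane, Nivasch and
Sharir~\cite{NS}, following Eppstein, proved the bound
$\Omega(\alpha^3n^3/\log^2n)$; our theorem removes the logarithms. For
halving hyperplanes, Sharir~\cite{Sharir} proved $O(n^{4-1/18})$ in $\R^4$,
where we get $O(n^{4-1/4})$. In higher dimensions the previous bounds are
those given by Rubin's exponents. In dimensions two and three the known
bounds~\cite{Dey,SST} are better than ours. The conjecture of Dey and Pach
was known for $k=2$~\cite{DP} and for $(d,k)=(2,3)$~\cite{Suk}.

Several ingredients have precedents. The last step of our proof is a fixed
point form of Gromov's argument; see also~\cite{DKW}. Kalai~\cite{Kalai84}
bounded face numbers using chains annihilated by many generic boundary
operators, and the vector $z$ of Lemma~\ref{lem:z} is of this kind.
Proposition~\ref{prop:good} is a Hilbert space relative of the product
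expansion of generic codes, due to Kalachev and Panteleev~\cite{KP}. The
first-letter decomposition in Lemma~\ref{lem:free} is a standard device for
free products, going back to Haagerup~\cite{Haagerup}. Our cost function is
the one behind Talagrand's small families~\cite{Talagrand}.

\section{Background material}\label{sec:back}
Throughout, $d\geq1$, and unspecified constants depend only on $d$.
Simplicial complexes are finite and contain the empty face. We write $C(K)$
for the augmented chain complex of $K$ over $\C$, \emph{graded by the number
of vertices}. Thus $C_0(K)$ is spanned by $\emptyset$. We use simplicial
approximation, the Hopf trace formula, and the fact that open covers of a
$d$-simplex have finite open refinements of multiplicity at most $d+1$.

\subsection{Fibres and their cost}
The \textbf{fibre} of a continuous map $\phi:|K|\to\R^d$ at $x$ is
\[
  \F(x)=\{\sigma\in K \mid x\in\phi(|\sigma|)\}.
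\]
A family of sets $G$ \textbf{underlies} a family $\F$ if every member of $\F$
contains a member of $G$. For $r>0$, the \textbf{cost} of a finite family is
\[
  \cost_r(\F)=\min\Big\{\sum_{\tau\in G}r^{-|\tau|}\ \Big|\
  G\text{ underlies }\F\Big\}.
\]
Cost is monotone and subadditive in $\F$.

\begin{lemma}\label{lem:hull}
If $\cost_r(\F)<1$, then $\F$ has an underlying family $G$, consisting of
nonempty subsets of members of $\F$, such that for every set $\sigma$,
\[
  \sum_{\tau\in G,\ \tau\supsetneq\sigma}r^{-|\tau\setminus\sigma|}\leq1.
\]
\end{lemma}
\begin{proof}
Let $G$ attain the minimum. It has no superfluous members, and
$\emptyset\notin G$ because $\emptyset$ costs $1$. If the inequality failed,
replacing the members that contain $\sigma$ by $\sigma$ would lower the cost.
\end{proof}

\subsection{Generic points}
A finite set in $\R^d$ is \textbf{generic} if its coordinates are
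algebraically independent.

\begin{lemma}\label{lem:generic}
There is a constant $M_d$ with the following property. If $Q\subset\R^d$ is
generic and $x\in\R^d$, then at most $M_d$ sets $\beta\subseteq Q$ with
$|\beta|\leq d$ have $x$ in the relative interior of their convex hull.
\end{lemma}
\begin{proof}
If there are too many, the sunflower lemma~\cite{ER} gives distinct such sets
$\beta_0,\dots,\beta_d$ of equal size whose pairwise intersections all equal
one set $\beta$. Since $\beta\subsetneq\beta_0$, the point $x$ is not in the
affine hull of $\beta$. Lift each point $q$ to $(q,1)\in\R^{d+1}$ and divide
by the span of $\beta$. The disjoint sets $\beta_i\setminus\beta$ then span
$d+1$ generic proper subspaces of a space of dimension at most $d+1$. Their
intersection is zero, yet it contains the nonzero image of $x$.
\end{proof}

\subsection{Hilbert spaces}
Tensor products of Hilbert spaces are completed, and all operators are
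bounded. Suppose a finite chain complex of Hilbert spaces is exact below its
top degree. Then its differentials have closed range, so it splits into its
top cycles and two-term complexes whose differential is an isomorphism.
Tensoring with a Hilbert space therefore preserves this exactness, and
tensors the top cycles.

Let $\Gamma$ be a countable group, acting on $\ell^2(\Gamma)$ by right
translation. A closed invariant subspace with orthogonal projection $P$ has
\textbf{von Neumann dimension} $\langle P\delta_1,\delta_1\rangle$, and
dimensions add over finite direct sums. We need one fact
\cite[Section~1.1]{Lueck}: if an equivariant operator between two such sums
is injective, then the dimension of its source is at most that of its target.

\section{Linear coarsenings of a vertex set}\label{sec:coarse}
Fix an integer $s\geq4$. A partition of a vertex set into $s$ clusters
assigns to each vertex a coordinate line of $\C^s$, that is, a subspace of
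relative dimension $1/s$. Its drawback is that two vertices of one cluster
cannot be told apart. We keep the relative dimension, but put the subspaces
in free position.

Let $V$ be a finite set and let $\Gamma$ be the free product of cyclic groups
$\Lambda_v$, $v\in V$, of order $s$. Put $W=\ell^2(\Gamma)$. Let
$A_v\subseteq W$ consist of the functions that are constant on every coset
$\Lambda_vg$, and let $P_v$ be the orthogonal projection onto $A_v$. The von
Neumann dimension of $A_v$ is $1/s$.

\begin{lemma}\label{lem:free}
Let $a_v$, $v\in V$, be positive operators on a Hilbert space $H$.
\begin{enumerate}
\item[(i)] $\|\sum_va_v\otimes P_v\|\leq
  2\max_v\|a_v\|+\frac2s\|\sum_va_v\|$.
\item[(ii)] Suppose that the $a_v$ are projections and
  $\|\sum_va_v\|\leq s/16$. Then
  \[
    S:H\otimes W\to\bigoplus_v a_vH\otimes A_v,\qquad
    Sy=\big((a_v\otimes P_v)y\big)_v,
  \]
  is surjective, and $\dist(y,\ker S)\leq2\|Sy\|$ for all $y$.
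\end{enumerate}
\end{lemma}
\begin{proof}
View $H\otimes W$ as a space of functions $\Gamma\to H$. Let $\Omega_v$ be
the set of reduced words whose first letter lies in $\Lambda_v$. These sets
are disjoint, and each coset $\Lambda_vg$ has exactly one element outside
$\Omega_v$. For $Y=(Y_v)\in\bigoplus_vH\otimes A_v$ write $Y_v=Y_v'+Y_v''$,
where $Y_v'$ is the restriction to $\Omega_v$. Then
$\|Y_v''\|^2=\|Y_v\|^2/s$. The row operator $(a_v^{1/2})_v$ has squared norm
$\|\sum_va_v\|$, so
\begin{equation}\label{eq:split}
  \Big\|\sum_va_v^{1/2}Y_v'\Big\|^2=\sum_v\|a_v^{1/2}Y_v'\|^2,\qquad
  \Big\|\sum_va_v^{1/2}Y_v''\Big\|^2\leq
  \frac1s\Big\|\sum_va_v\Big\|\,\|Y\|^2.
\end{equation}
Define $RY=\sum_va_v^{1/2}Y_v$. As $RR^*=\sum_va_v\otimes P_v$, part (i)
follows from~\eqref{eq:split}.

In (ii), $S^*$ is the restriction of $R$ to $\bigoplus_va_vH\otimes A_v$,
where~\eqref{eq:split} gives
\[
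  \|S^*Y\|\geq\big(\sqrt{1-1/s}-\tfrac14\big)\|Y\|\geq\tfrac12\|Y\|.
\]
Hence $S$ has a right inverse of norm at most $2$.
\end{proof}

\subsection{The coarsened complex}
Now let $V=V_1\sqcup\dots\sqcup V_m$ be divided into $m$ colours. A set is
\textbf{colourful} if it has at most one element of each colour. Apply the
construction above to each $V_j$, obtaining $\Gamma_j$ and $W_j$. Add to
$V_j$ a \textbf{dummy vertex} $*_j$ with $A_{*_j}=W_j$ and $P_{*_j}=1$, and
call the enlarged set $V_j^+$. Put
\[
  T=W_1\otimes\dots\otimes W_m=\ell^2(\Gamma_1\times\dots\times\Gamma_m).
\]
For colourful $\tau$ let $P_\tau$ be the projection of $T$ that acts by $P_v$
in the colour of each $v\in\tau$, and by the identity in the other colours.

\begin{lemma}\label{lem:norm}
Let $w_\tau\geq0$ be weights on the colourful subsets of $V$. If
$\sum_{\tau\supseteq\sigma}w_\tau s^{-|\tau\setminus\sigma|}\leq M$ for every
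$\sigma$, then $\|\sum_\tau w_\tau P_\tau\|\leq5^mM$.
\end{lemma}
\begin{proof}
This is clear for $m=0$. For $m\geq1$, write the operator as
$a_0\otimes1+\sum_{v\in V_m}a_v\otimes P_v$. Here $a_0=\sum w_\tau P_\tau$
and $a_v=\sum w_{\tau\cup\{v\}}P_\tau$, with $\tau$ in the first $m-1$
colours. The weights of $a_0$, of each $a_v$, and of $\frac1s\sum_va_v$ all
satisfy the hypothesis. By induction these operators have norm at most
$5^{m-1}M$. Now apply Lemma~\ref{lem:free}(i).
\end{proof}

Form the orthogonal sum $\mathbf A_j=\bigoplus_{v\in V_j^+}A_v$. Thanks to
the dummy vertex, $w\mapsto(P_vw)_v$ embeds $W_j$ as a closed subspace of
$\mathbf A_j$. Its orthogonal complement is
\[
  L_j=\Big\{(\xi_v)\in\mathbf A_j\ \Big|\ \sum_v\xi_v=0\text{ in }W_j\Big\}.
\]
Let $\mathbf A=\mathbf A_1\otimes\dots\otimes\mathbf A_m$, and let $\Pi_j$
project its $j$-th factor orthogonally onto $L_j$. Note that
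$\mathbf A=\bigoplus_eP_eT$, where $e$ runs over the colourful $m$-sets,
dummy vertices allowed.

For colourful $\sigma\subseteq\bigcup_jV_j^+$, let
$D_\sigma\subseteq\mathbf A$ be the tensor product of the summands $A_v$ for
$v\in\sigma$ and of the spaces $L_j$ for the colours missing from $\sigma$.
The \textbf{coarsened complex} $D$ has $D_k=\bigoplus_{|\sigma|=k}D_\sigma$.
If $\sigma=\{v_1,\dots,v_k\}$ has colours $j_1<\dots<j_k$ and
$\xi\in D_\sigma$, then
\[
  \partial\xi=\sum_{i=1}^k(-1)^{i-1}\Pi_{j_i}\xi,
\]
the $i$-th term being placed in $D_{\sigma\setminus\{v_i\}}$. In other words,
$D$ is the tensor product of the two-term complexes $\mathbf A_j\to L_j$.

\begin{definition}
Let $G$ be a family of colourful subsets of $V$. Let $D(G)$ be the subcomplex
of $D$ formed by those $D_\sigma$ for which $\sigma$ contains no member of
$G$. The family $G$ is \textbf{good} if $D(G)$ is exact in all degrees below
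$m$. It is \textbf{$\eta$-sparse} if for every $\sigma$,
\[
  \sum_{\tau\in G,\ \tau\supsetneq\sigma}s^{-|\tau\setminus\sigma|}\leq\eta.
\]
\end{definition}

Sparsity parameters add under unions. On $T$ we define a seminorm and its
kernel by
\[
  |y|_G^2=\sum_{\tau\in G}\|P_\tau y\|^2,\qquad
  Z(G)=\{y\in T\mid |y|_G=0\}.
\]
The top cycles of $D$ form the space $\bigotimes_jL_j^\perp$, so they are the
vectors $(P_ey)_e$ with $y\in T$. Such a cycle lies in $D(G)$ if and only if
$P_ey=0$ whenever $e$ contains some $\tau\in G$. For these $e$ we have
$P_e\leq P_\tau$, with equality when $e\setminus\tau$ consists of dummy
vertices. We may therefore identify the top cycles of $D(G)$ with $Z(G)$.

\begin{proposition}\label{prop:good}
For every $m\geq0$ there are $\eta_m\in(0,1]$ and $\kappa_m\geq1$,
independent of $s$ and $V$, such that every $\eta_m$-sparse family $G$ is
good and satisfies
\begin{equation}\label{eq:gap}
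  \dist(y,Z(G))\leq\kappa_m|y|_G\qquad\text{for all }y\in T.
\end{equation}
\end{proposition}
\begin{proof}
For $m=0$ we have $T=\C$, the family $G$ is empty or $\{\emptyset\}$, and
$\eta_0=\kappa_0=1$ will do. Let $m\geq1$, write $\kappa=\kappa_{m-1}$, and
set
\[
  \eta_m=\min\big\{\eta_{m-1}/2,\ (16\cdot5^{m-1}\kappa^2)^{-1}\big\}.
\]
Let $G_0$ consist of the members of $G$ that avoid $V_m$. For $v\in V_m^+$
let $G_v=\{\tau\setminus\{v\}\mid v\in\tau\in G\}$, which is empty for the
dummy vertex. These are $\eta_m$-sparse families in $m-1$ colours. The
induction hypothesis thus applies to $G_0$ and to each $G_0\cup G_v$. Put
\[
  Z_0=Z(G_0)\ \supseteq\ Z_v=Z(G_0\cup G_v),
\]
and let $a_v$ be the projection of $Z_0$ onto the orthogonal complement of
$Z_v$. For $y\in Z_0$, the induction hypothesis gives
\begin{equation}\label{eq:av}
  \|a_vy\|=\dist(y,Z_v)\leq\kappa|y|_{G_v}.
\end{equation}
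The weights $w_\tau=\#\{v\mid\tau\in G_v\}$ satisfy the hypothesis of
Lemma~\ref{lem:norm} with $M=\eta_ms$, because $G$ is $\eta_m$-sparse.
Squaring~\eqref{eq:av} and summing over $v$, we get
\[
  \Big\|\sum_va_v\Big\|\leq\kappa^2\Big\|\sum_\tau w_\tau P_\tau\Big\|
  \leq\kappa^2\,5^{m-1}\eta_ms\leq s/16.
\]
So Lemma~\ref{lem:free}(ii) applies to
$S:Z_0\otimes W_m\to\bigoplus_{v\in V_m}a_vZ_0\otimes A_v$.

\begin{description}
\item[Goodness:] Sorting the sets $\sigma$ by their vertex of colour $m$
gives a short exact sequence of complexes
\[
  0\to D(G_0)\otimes L_m\to D(G)\to
  \bigoplus_{v\in V_m^+}D(G_0\cup G_v)\otimes A_v\to0,
\]
with degrees raised by one on the right. The left complex has homology only
in degree $m-1$, and the right one only in degree $m$. It suffices to show
that the connecting map is onto. Up to sign, this map is
\[
  \Pi_m:\bigoplus_{v\in V_m^+}Z_v\otimes A_v\longrightarrow Z_0\otimes L_m.
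\]
Let $\ell=(\ell_v)\in Z_0\otimes L_m$. Choose $y\in Z_0\otimes W_m$ with
$Sy=((a_v\otimes1)\ell_v)_v$, and put $\xi_v=\ell_v-(1\otimes P_v)y$ for
$v\in V_m^+$. Then $(a_v\otimes1)\xi_v=0$; for the dummy vertex this holds
because $a_v=0$. Hence $\xi_v\in Z_v\otimes A_v$. Moreover $\Pi_m\xi=\ell$,
since $((1\otimes P_v)y)_v\in Z_0\otimes L_m^\perp$.

\item[The estimate:] Let $y\in T$, and let $y_0$ be its projection onto
$Z_0\otimes W_m$. We regard vectors as functions on $\Gamma_m$ and apply
inequalities pointwise. The induction hypothesis for $G_0$ gives
$\|y-y_0\|\leq\kappa|y|_G$. Applying~\eqref{eq:av} to $(1\otimes P_v)y_0$
gives $\|Sy_0\|\leq\kappa|y_0|_G$. By Lemma~\ref{lem:norm} with $M=2$,
\[
  |y_0|_G\leq|y|_G+\sqrt{2\cdot5^m}\,\|y-y_0\|
  \leq\big(1+\kappa\sqrt{2\cdot5^m}\big)|y|_G.
\]
If $u\in\ker S$, then $u\in Z_0\otimes W_m$ and
$(1\otimes P_v)u\in Z_v\otimes A_v$ for all $v$, so $u\in Z(G)$. Therefore
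$\dist(y,Z(G))\leq\|y-y_0\|+2\|Sy_0\|$. This proves~\eqref{eq:gap} with
$\kappa_m=\kappa+2\kappa(1+\kappa\sqrt{2\cdot5^m})$.\qedhere
\end{description}
\end{proof}

\subsection{A sandwich theorem for coloured complexes}
Let $m=d+1$, and let $K$ be a complex of colourful subsets of $V$ with
\begin{equation}\label{eq:dense}
  f_d(K)>s\,f_{d-1}(K).
\end{equation}
This inequality alone lets us map the coarsened complex to $K$.

\begin{lemma}\label{lem:z}
There is a chain map $\pi:D\to C(K)$ that is nonzero on $D_\emptyset$, sends
$D_\sigma$ into $\C\sigma$ for $\sigma\in K$, and vanishes on all other
$D_\sigma$.
\end{lemma}
\begin{proof}
Let $e$ and $\tau$ run over the faces of $K$ of dimension $d$ and $d-1$,
respectively. Consider the equivariant operator
\[
  \bigoplus_eP_eT\to\bigoplus_\tau P_\tau T,\qquad
  (z_e)_e\mapsto\Big(\sum_{e\supset\tau}z_e\Big)_\tau.
\]
Its source has dimension $f_d\,s^{-d-1}$ and its target has dimension
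$f_{d-1}\,s^{-d}$. By~\eqref{eq:dense} its kernel contains some $z\neq0$.
Regard $z$ as an element of $\mathbf A$. The equations defining the kernel
say that $\Pi_jz=z$ for every $j$, so $z\in D_\emptyset$.

For $\xi\in D_\sigma$ put $\pi(\xi)=\langle\xi,z\rangle\,\sigma$, with
$\sigma$ oriented by the order of the colours. The inner product vanishes
unless $\sigma$ lies in a $d$-face of $K$. Since
$\langle\Pi_j\xi,z\rangle=\langle\xi,z\rangle$, the map $\pi$ commutes with
$\partial$. Finally, $\pi(z)=\|z\|^2\,\emptyset$.
\end{proof}

\begin{theorem}\label{thm:sandwich}
Let $\phi:|K|\to X$ be a continuous map to a $d$-simplex, with $K$ as above.
Let $\{U_i\}$ be a finite open cover of $X$ of multiplicity at most $d+1$.
For each $i$, let $G_i$ be an $\eta$-sparse family of nonempty colourful sets
underlying the faces whose image meets $U_i$. Then $(d+1)\eta>\eta_{d+1}$.
\end{theorem}
\begin{proof}
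Suppose not. Choose a triangulation $N$ of $X$ so fine that, for every
nonempty $\nu\in N$, the set
\[
  I(\nu)=\{i\mid U_i\text{ contains the open star of each vertex of }\nu\}
\]
is nonempty. It has at most $d+1$ elements, so
$G_\nu=\bigcup_{i\in I(\nu)}G_i$ is good by Proposition~\ref{prop:good}. If
$\emptyset\neq\nu'\subseteq\nu$, then $I(\nu')\supseteq I(\nu)$ and hence
$D(G_{\nu'})\subseteq D(G_\nu)$. We build chain maps
\[
  C(N)\xrightarrow{\ g\ }D\xrightarrow{\ \pi\ }C(K)
  \xrightarrow{\ \phi_\#\ }C(N).
\]

Choose $g(\emptyset)\in D_\emptyset$ with $\pi g(\emptyset)=\emptyset$. It
lies in every $D(G_\nu)$, as $\emptyset\notin G_\nu$. We now define
$g(\nu)\in D(G_\nu)$ by induction on $|\nu|$. The element $g(\partial\nu)$ is
a cycle of $D(G_\nu)$ of degree $|\nu|-1\leq d<m$. By goodness it is the
boundary of an element of $D(G_\nu)$, which we take as $g(\nu)$.

Let $h$ be a simplicial approximation of $\phi$ on a subdivision of $K$. Let
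$\phi_\#$ be the subdivision chain map followed by the chain map of $h$.
Suppose that a nonempty $\nu$ occurs in $\phi_\#(\sigma)$. Then some vertex
$u\in|\sigma|$ of the subdivision has $h(u)\in\nu$, and $\phi(u)$ lies in the
open star of $h(u)$. So $\phi(|\sigma|)$ meets $U_i$ for $i\in I(\nu)$, and
$\sigma$ contains a member of $G_\nu$. No such $\sigma$ occurs in
$\pi g(\nu)$.

Consequently $\phi_\#\pi g$ has trace $0$ on $C_k(N)$ for all $k\geq1$, and
trace $1$ on $C_0(N)$. But $C(N)$ is exact, so the alternating sum of these
traces is zero by the Hopf trace formula. This is a contradiction.
\end{proof}

\section{Selecting points in Euclidean space}\label{sec:select}
From now on $K$ is any complex of dimension $d$, and
$t=f_d(K)/f_{d-1}(K)$.

\subsection{The selection theorem}
\begin{proposition}\label{prop:cost}
Let $r=\eta_{d+1}t/(8(d+1)^2)$. Every continuous map $\phi:|K|\to\R^d$ has a
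fibre with $\cost_r(\F(x))\geq1$.
\end{proposition}
\begin{proof}
If $r\leq1$, any nonempty fibre will do. Otherwise $t>8(d+1)^2$, and
$s=\lceil t/(2d+2)\rceil$ satisfies $4\leq s<t/(d+1)$. Colour the vertices
independently and uniformly with $d+1$ colours, and let $K'$ be the
subcomplex of colourful faces. The expectation of $f_d(K')-sf_{d-1}(K')$ is
\[
  \frac{(d+1)!}{(d+1)^{d+1}}\big(f_d(K)-(d+1)s\,f_{d-1}(K)\big)>0.
\]
Fix a colouring for which $K'$ satisfies~\eqref{eq:dense}, and a $d$-simplex
$X\supseteq\phi(|K|)$.

Suppose that all fibres cost less than $1$. Then so do the fibres of the
restriction to $K'$. For each $x\in X$, Lemma~\ref{lem:hull} gives a family
$G_x$ of nonempty colourful sets underlying the latter fibre. As $r\leq s$,
it is $(r/s)$-sparse. Images of faces are compact, so $G_x$ also underlies
the faces of $K'$ whose image meets a small neighbourhood of $x$. Refine
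these neighbourhoods to a finite open cover of $X$ of multiplicity at most
$d+1$. Since $(d+1)r/s\leq\eta_{d+1}$, this contradicts
Theorem~\ref{thm:sandwich}.
\end{proof}

\begin{theorem}\label{thm:select}
There is $c=c(d)>0$ such that, for every continuous map $\phi:|K|\to\R^d$,
some point lies in the images of at least $(ct)^{d+1}$ faces of dimension
$d$, at least $ct$ of which are pairwise disjoint. If $\phi$ is affine on
faces and sends the vertices to distinct points of a generic set, then the
point can be taken in the interiors of these images.
\end{theorem}
\begin{proof}
Let $r$ be as in Proposition~\ref{prop:cost}. If $r<2M_d$, then $t$ is
bounded and, for small $c$, a single face suffices. So assume $r\geq2M_d$. We
claim that some point is covered in the required way by a family
$\mathcal E$ of $d$-faces with $\cost_r(\mathcal E)\geq1/2$.

In the generic affine case take $x$ from Proposition~\ref{prop:cost}, and let
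$\mathcal E$ consist of the $d$-faces with $x$ in the interior of their
image. By Lemma~\ref{lem:generic}, the rest of $\F(x)$ has an underlying
family of at most $M_d$ nonempty sets. It therefore costs at most
$M_d/r\leq1/2$, and the claim follows by subadditivity.

Next let $\phi$ be generic and affine on a subdivision of $K$. Take $x$ as
before, and let $\mathcal E$ consist of all $d$-faces in $\F(x)$. At most
$M_d$ open simplices of the subdivision of dimension below $d$ have $x$ in
their image. Their carriers in $K$ underlie $\F(x)\setminus\mathcal E$, so
the claim holds again. An arbitrary $\phi$ is a uniform limit of such maps.
Along a subsequence $\mathcal E$ is constant and the points converge, which
proves the claim in general.

Since $\mathcal E$ underlies itself, $|\mathcal E|\geq r^{d+1}/2$. Suppose
that a maximal pairwise disjoint subfamily of $\mathcal E$ has $k$ members.
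Their $k(d+1)$ vertices, taken as singletons, underlie $\mathcal E$. Hence
$k\geq r/(2d+2)$.
\end{proof}

\begin{corollary}\label{cor:ssl}
If $K$ has $n$ vertices and $\alpha\binom n{d+1}$ faces of dimension $d$,
then every continuous map $|K|\to\R^d$ covers some point by at least
$c_d\,\alpha^{d+1}\binom n{d+1}$ of these faces.
\end{corollary}
\begin{proof}
We have $f_{d-1}\leq\binom nd$, so
$t\geq\alpha(n-d)/(d+1)\geq\alpha n/(d+1)^2$.
\end{proof}

\begin{example}\label{ex:sharp}
The exponent $d+1$ in Corollary~\ref{cor:ssl} cannot be lowered. Let $q\geq2$
and $h\geq q^{d-1}$ be integers. Take $d+1$ colour classes, each a copy of
$\mathbb Z/q\times\{1,\dots,h\}$, so that $n=(d+1)qh$. Let $K$ be generated
by the colourful $(d+1)$-sets whose first coordinates sum to zero. Then
$\alpha=\Theta(1/q)$. Group the $d$-faces into \emph{blocks} according to
their first coordinates. Each block has $h^{d+1}$ members, and each
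$(d-1)$-face lies in members of only one block.

Choose generic points $p_b$ for the blocks $b$, and $p_\sigma$ for the
nonempty faces $\sigma$ of dimension at most $d-2$. Send the barycentre of
such a $\sigma$ to $p_\sigma$. Send the barycentre of any other nonempty face
to the point of its block. Extend affinely over the barycentric subdivision.
The image of a $d$-face $e$ is then a union of simplices with at most $d$
vertices. Each of these vertices is either $p_b$ with $e\in b$, or $p_\sigma$
with $\sigma\subseteq e$.

A point $p_b$ is used by $h^{d+1}$ faces $e$, and a point $p_\sigma$ by at
most $q^{d-1}h^d\leq h^{d+1}$. By Lemma~\ref{lem:generic}, no point of $\R^d$
is covered by more than $M_dh^{d+1}=O(\alpha^{d+1}n^{d+1})$ faces of
dimension $d$.
\end{example}

\subsection{Halving hyperplanes}
Let $Q\subset\R^d$ consist of $n$ points, no $d+1$ of them on a hyperplane. A
\textbf{halving facet} is a simplex spanned by $d$ points of $Q$ whose
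hyperplane has equally many points of $Q$ on either side. Lov\'asz's lemma
states that a line parallel to no halving facet meets the relative interiors
of $O(n^{d-1})$ of them~\cite[Section~11.3]{Matousek}. The following
deduction is the standard one.

\begin{corollary}
For $d\geq2$, the set $Q$ has $O(n^{d-1/d})$ halving facets.
\end{corollary}
\begin{proof}
A small perturbation makes $Q$ generic without changing its halving facets.
Let there be $h\geq1$ of them. They generate a complex of dimension $d-1$
with $t\geq h/\binom n{d-1}$. Apply Theorem~\ref{thm:select} to the
projection onto the first $d-1$ coordinates. We get a vertical line meeting
the relative interiors of at least $(ct)^d$ halving facets. Hence
$t^d=O(n^{d-1})$.
\end{proof}

A halving bound $O(n^{d-\gamma})$ implies the bound
$O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-\gamma})$ on the number of
$k$-element subsets that can be cut off by a
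hyperplane~\cite[Section~11.1]{Matousek}. This now holds with $\gamma=1/d$.

\subsection{Strongly crossing simplices}
Simplices are \textbf{strongly crossing} if they are pairwise vertex-disjoint
and their interiors have a common point.

\begin{corollary}
A family of $d$-simplices spanned by $n$ generic points of $\R^d$, no $k$ of
them strongly crossing, has $O(kn^d)$ members.
\end{corollary}
\begin{proof}
For the complex generated by the family, Theorem~\ref{thm:select} gives
$ct<k$. Thus $f_d<c^{-1}k\binom nd$.
\end{proof}

The simplices with a vertex in a fixed set of $k-1$ points show that this
order is correct for $2\leq k\leq n$. Genericity is needed only to speak of
interiors. For an arbitrary point set, the same bound holds if no $k$
vertex-disjoint closed simplices of the family share a point.

\section{Intersection patterns of non-good covers}\label{sec:helly}
Let $U_1,\dots,U_n$ be open subsets of $\R^d$. Put
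$U_\sigma=\bigcap_{i\in\sigma}U_i$ and $U_\emptyset=\R^d$. We write $b_q$ for
Betti numbers over a fixed field $\mathbb F$, and in this section chains are
singular and graded by dimension.

Kalai and Meshulam conjectured a fractional Helly theorem under the
assumption that the Betti numbers of $U_\sigma$ grow at most polynomially in
$|\sigma|$; see~\cite{Kalai04} and the formulation in~\cite{GHP}. It asserts
that if a positive fraction of the $(d+1)$-tuples intersect, then a positive
fraction of the sets share a point. This was known for bounded~\cite{GHP} and
very slowly growing~\cite{ABG} Betti numbers, and those results need only the
lower half of the degrees. We show that, when all degrees are controlled, no
growth condition is required. Here generic lines suffice as a coarsening.

\begin{theorem}\label{thm:helly}
If no point lies in more than $r\geq1$ of the sets, then
\[
  \sum_{|\sigma|=d+1}b_0(U_\sigma)\leq
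  \sum_{p=1}^dr^{d+1-p}\sum_{|\sigma|=p}b_{d-p}(U_\sigma).
\]
\end{theorem}
\begin{proof}
Extending $\mathbb F$ if necessary, choose $w_1,\dots,w_n\in\mathbb F^r$ such
that any $r$ or fewer are independent. Let $S^j$ be the $j$-th symmetric
power of $\mathbb F^r$, so that $\dim S^j\leq r^j$. Let $B$ be the total
complex of
\[
  B_{p,q}=\bigoplus_{|\sigma|=p}C_q(U_\sigma)\otimes S^{d+1-p},
  \qquad0\leq p\leq d+1.
\]
The horizontal differential deletes an index $i$ from $\sigma$, with the
usual sign, and multiplies by $w_i$.

To a singular simplex attach the set $I$ of all $i$ such that $U_i$ contains
its image. Then $|I|\leq r$, and $I$ can only grow on passing to faces.
Filter $B$ by $|I|$. The quotients are direct sums of the complexes
\[
  \Big(C(U_I)\Big/\sum_{j\notin I}C(U_{I\cup\{j\}})\Big)\otimes E_I,
\]
where $E_I$ is the part of total degree $d+1$ of the Koszul complex of
$(w_i)_{i\in I}$. These linear forms are independent, so $E_I$ has homology
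only at $p=0$. The first factor computes the homology of a pair of open
subsets of $\R^d$. This vanishes in degree $d+1$, since such sets have no
homology in degrees $d$ and above. By the K\"unneth formula each quotient has
$H_{d+1}=0$, and hence $H_{d+1}(B)=0$.

Let $B'\subseteq B$ be formed by the columns $p\leq d$. It follows that
$H_{d+1}(B/B')=\bigoplus_{|\sigma|=d+1}H_0(U_\sigma)$ injects into $H_d(B')$.
Filtering $B'$ by columns bounds $\dim H_d(B')$ by the right-hand side of the
theorem. The column $p=0$ contributes nothing, as $H_d(\R^d)=0$.
\end{proof}

\begin{corollary}
Suppose that $n>d$ and that $b_{d-p}(U_\sigma)\leq b$ whenever
$1\leq p=|\sigma|\leq d$. If $\alpha\binom n{d+1}>0$ of the $(d+1)$-tuples
intersect, then some point lies in at least $c_d\,\alpha n/b$ of the sets.
\end{corollary}
\begin{proof}
Let $r\leq n$ be the largest number of sets with a common point.
Theorem~\ref{thm:helly} gives $\alpha\binom n{d+1}\leq d\,b\,r\,n^d$.
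\end{proof}

\section{Conclusions and future work}
A linear coarsening lets any complex stand in for a complete one on about
$f_d/f_{d-1}$ vertices. For continuous maps this loses only a constant
factor. We have not tried to optimize that constant, and the recursion in
Proposition~\ref{prop:good} makes it doubly exponentially small in $d$.

For straight simplices and $d\geq2$, the best exponent remains unknown. It
lies between $2$ (see~\cite{NS}) and $d+1$. By Example~\ref{ex:sharp}, any
improvement must use straightness in an essential way. It would also be
interesting to combine Proposition~\ref{prop:cost} with the local structure
of halving facets, which is what gives the stronger bounds in dimensions two
and three.

\end{document}
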